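\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\bB}{\mathbf B}
\newcommand{\ol}{\overline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Rep}{Rep}
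\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{Tensor categories of bounded degree and Thoma's theorem for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if the simple objects of a rigid $C^*$-tensor category, or of a complex fusion category, have dimension at most $n$, then the category is Morita equivalent to a group-graded extension of a fusion category whose size is bounded in terms of $n$. As a consequence, we obtain Thoma's theorem for unimodular discrete quantum groups, Moore's theorem for compact quantum groups, and the Isaacs--Passman theorem for semisimple Hopf algebras.
\end{abstract}

\section{Introduction}

Kaplansky \cite{Kap} initiated the study of groups whose irreducible representations have bounded degree. Isaacs and Passman \cite{IP} proved that a discrete group with all degrees at most $n$ has an abelian subgroup of index bounded in terms of $n$, and Moore \cite{Moo} characterized the locally compact groups of bounded degree. Thoma \cite{Tho} showed that for discrete groups a much weaker hypothesis suffices: the group is of type I if and only if it is virtually abelian.

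The quantum versions of these theorems have been approached from several sides. Banica and Chirvasitu \cite{BCh} took up Thoma's theorem for discrete quantum groups and constructed finite dimensional matrix models under a virtual commutativity hypothesis; this is the direction from structure to type I. Krajczok and So\l tan \cite{KS} proved that a compact quantum group of bounded degree is of Kac type. For semisimple Hopf algebras and fusion categories, there are structure results when the degrees are at most two or take very few values \cite{BN,NP}. To our knowledge, the general question has remained open.

\begin{problem}\label{qprob}
Which unimodular discrete quantum groups are of type I? Which compact quantum groups, and which semisimple Hopf algebras, have representations of bounded degree?
\end{problem}

\noindent The literal translation of the classical answer is false. The $C^*$-algebra of the quantum permutation group $S_4^+$ embeds in $M_4(C(SU(2)))$ \cite{BCo}, and so it is of type I. But it is noncommutative and has the fusion rules of $SO(3)$, so its only commutative Hopf subalgebra is $\C$. Part of the problem is therefore to find the right meaning of ``virtually abelian''.

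All the cases of Problem \ref{qprob} lead to one question about tensor categories. Call the supremum of the dimensions of the simple objects the \emph{degree} of the category. For the bimodule category of a subfactor, finite degree means that the dimensions attached to the vertices of the principal graph are bounded.

\begin{problem}\label{cprob}
Describe the tensor categories of finite degree.
\end{problem}

The main results are the following.
\begin{enumerate}
\item We solve Problem \ref{cprob} for rigid $C^*$-tensor categories and for complex fusion categories (Theorem \ref{main}). If $\cC$ has degree at most $n$, then it contains a connected algebra $A$ of dimension at most $n$ whose category of bimodules is a group-graded extension of a fusion category of rank at most $f(n)$. Conversely, all categories obtained in this way have finite degree. No amenability, finite generation or countability is assumed.
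\item We solve Problem \ref{qprob}. A compact quantum group $\G$ of Kac type has a type I function algebra if and only if it has a finite quantum subgroup $\F$ for which the algebra of functions on the \emph{double coset space} $\F\backslash\G/\F$ is commutative (Theorem \ref{thoma}). The corresponding conditions characterize bounded degree for compact quantum groups and for semisimple Hopf algebras, with uniform bounds (Theorem \ref{moore}).
\item For each $n$, only finitely many non-pointed fusion categories of degree at most $n$ have no nontrivial proper fusion subcategory. We also extend P.~M.~Neumann's theorem on the commuting probability of finite groups \cite{Neu2} to fusion categories (Corollary \ref{fusioncor}).
\end{enumerate}

The proof of (1) has three steps. We first factor every simple object as $UgV$, where $g$ is an invertible bimodule and $(U,V)$ comes from a finite list. A version of B.~H.~Neumann's covering lemma \cite{Neu1} then gives a Morita equivalent category in which the invertible objects have finite index. These two steps are modelled on the theorem of Schlichting and Bergman--Lenstra on uniformly commensurable subgroups \cite{Sch,BL}, except that here the group has to be found. The last step is an analogue of Schur's theorem that a centre-by-finite group has finite commutator subgroup. It is false at the level of fusion rules (Remark \ref{ring}).

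We phrase this step in the language of Das, Ghosh and Gupta \cite{DGG}: affine morphisms carry a faithful trace, and Hilbert affine modules are governed by unitary commutativity constraints. The module defined by the trace has an explicit constraint, the regular half-braiding of Neshveyev and Yamashita \cite{NY}. We use it to slide a strand across an averaged loop, which turns an approximate grading into an exact one. For fusion categories, this averaging is Ocneanu rigidity \cite{ENO}.

The function $f$ that comes out of the proof is very large, and we make no attempt to optimize it.

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}
Throughout, $\cC$ is of one of the following two kinds (see \cite{NT,EGNO}).
\begin{itemize}
\item[(U)] A rigid $C^*$-tensor category with simple unit, closed under direct sums and subobjects. Here $d$ is the intrinsic dimension, and a \emph{separable algebra} means a Q-system.
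\item[(F)] A fusion category over $\C$. Here $d$ is the Frobenius--Perron dimension.
\end{itemize}
We work in the $2$-category $\bB$ of indecomposable separable algebras in $\cC$ and their bimodules. Its objects are written $a,b,c$, and $o$ is the trivial algebra, so that $\bB(o,o)=\cC$. We use the following notation and standard facts.
\begin{enumerate}
\item The product of $X\in\bB(a,b)$ and $Y\in\bB(b,c)$ is $XY\in\bB(a,c)$, and $\ol X\in\bB(b,a)$ is the dual of $X$. The categories $\bB(a,b)$ are semisimple and Frobenius reciprocity holds. The categories $\bB(a,a)$ are the ones Morita equivalent to $\cC$.
\item $\Irr(a,b)$ is the set of isomorphism classes of simple objects of $\bB(a,b)$, and $X\prec Y$ means that $X$ is isomorphic to a summand of $Y$. The group of classes of invertible objects of $\bB(a,a)$ is $\Gamma_a$. For a set $S\subset\Irr(a,a)$, we write $S^k$ for the set of simple summands of $k$-fold products of elements of $S$.
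\item The function $d$ extends additively and multiplicatively to $\bB$, with $d(\ol X)=d(X)\geq1$ for $X\ne0$. Thus $X$ has at most $d(X)$ simple summands. If $X$ is simple and not invertible, then $X\ol X\neq1$ and so $d(X)\geq\sqrt2$.
\item An algebra $B$ is \emph{connected} if it contains the unit object exactly once. Every connected separable algebra $B\in\bB(a,a)$ is isomorphic to $U\ol U$ for some $c$ and some $U\in\Irr(a,c)$. Every left $B$-module in $\bB(a,b)$ is then isomorphic to $UX$ for some $X\in\bB(c,b)$ (see \cite{CHJP,DR}). In case (U) the isomorphisms and modules need not be unitary, since every module is a summand of a free one.
\item If $U\in\Irr(o,a)$ and $A=U\ol U$, then $\bB(o,a)$ and $\bB(a,a)$ are the categories of right $A$-modules and of $A$-bimodules in $\cC$.
\end{enumerate}

\begin{rem}\label{degree}
Suppose $\cC$ has degree at most $n$, and let $U\in\Irr(o,a)$. Each $W\in\Irr(o,a)$ is a summand of $W\ol UU$, hence of $YU$ for some $Y\in\Irr\cC$. So $d(W)\leq n\,d(U)$. In the same way, $\bB(a,a)$ has degree at most $n\,d(U)^2$.
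\end{rem}

\subsection{Subalgebras of $X\ol X$}

\begin{lem}\label{subalg}
Let $X\in\Irr(a,b)$. Let $B\subset X\ol X$ be a unital subalgebra which is a sum of isotypic components, and whose set of simple summands is closed under duality. Then $B$ is a connected separable algebra. If $B\cong U\ol U$ as algebras, then $X\cong UX'$ for a simple $X'$.
\end{lem}

\begin{proof}
Put $A=X\ol X$, with multiplication $m$. Composing $m$ with the projection $\epsilon:A\to1$ gives a nondegenerate pairing. It pairs the $Y$-isotypic component with the $\ol Y$-isotypic one, so its restriction to $B$ is nondegenerate.

In case (U), let $R:1\to AA$ be the adjoint of the pairing, so that $m^*=(1\otimes m)(R\otimes1)=(m\otimes1)(1\otimes R)$. The projection $p$ onto $B$ satisfies $(p\otimes1)R=(1\otimes p)R$, so the same two formulas hold for the multiplication $m_B$ of $B$. Together with associativity they give the Frobenius relations. Then $m_Bm_B^*$ is a bimodule endomorphism of the connected algebra $B$, hence a positive scalar. So $B$ is a Q-system.

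In case (F), nondegeneracy shows that $\epsilon$ does not vanish on any nonzero ideal of $B$. Such an ideal therefore contains the unit, and $B$ is simple. A simple algebra in a finite tensor category is exact \cite{CST}, and an exact algebra in a complex fusion category is separable \cite{EGNO}.

Finally, $X$ is a left $B$-module by restriction, so $X\cong UX'$ by (4). The factor $X'$ is simple because $X$ is.
\end{proof}

The next lemma is a quantitative form of a well-known rigidity property (compare \cite{IK,ENO}).

\begin{lem}\label{rigid}
An object $Y\in\bB(a,a)$ with $d(Y)\leq t$ carries at most $2^{t^3}$ separable algebra structures, up to algebra isomorphism.
\end{lem}

\begin{proof}
The associative multiplications on $Y$ form a variety cut out by quadratic equations in $\Hom(YY,Y)$, a space of dimension at most $t^3$. By B\'ezout's inequality it has at most $2^{t^3}$ irreducible components. For a separable multiplication $m$, every Hochschild $2$-cocycle is a coboundary. This says that the Zariski tangent space at $m$ equals the tangent space of the $\mathrm{Aut}(Y)$-orbit of $m$. The orbit is therefore open and dense in a component, and different orbits give different components.
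\end{proof}

\subsection{Gradings}
A \emph{grading} of a tensor category $\cD$ by a group $\Gamma$ is a map $\partial:\Irr\cD\to\Gamma$ with $\partial Z=\partial X\,\partial Y$ whenever $Z\prec XY$. If $\partial$ is surjective, $\cD$ is a \emph{$\Gamma$-graded extension} of its trivial component $\cD_e$. The \emph{adjoint subcategory} $\cD_{ad}$ is generated by the summands of the objects $X\ol X$ with $X\in\Irr\cD$. The following is due to Gelaki and Nikshych \cite{GN}; we include the proof, since $\Irr\cD$ may be infinite.

\begin{lem}\label{universal}
$\cD$ is a group-graded extension of $\cD_{ad}$.
\end{lem}

\begin{proof}
Write $\cE=\cD_{ad}$. The sets $\cE X$ of simple summands of the objects $EX$, $E\in\cE$, partition $\Irr\cD$. Let $X,Y$ be simple and let $Z,Z'\prec XY$ be simple. Then $Y\prec\ol XZ$, so $Z'\prec X\ol XZ$. Thus all summands of $XY$ lie in one coset, and $Z'\ol Z\in\cE$. It follows that $XY\ol Y\,\ol X\in\cE$. Since $XY\ol Y\prec(XY\ol Y\,\ol X)X$, we get $X\cE\subset\cE X$. Hence the cosets form a group, with $(\cE X)^{-1}=\cE\ol X$.
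\end{proof}

\begin{lem}\label{support}
Let $X\in\Irr(a,b)$, and let $\partial$ be a grading of a full tensor subcategory of $\bB(a,a)$ containing $X\ol X$. Then $\{\partial Y:Y\prec X\ol X,\ Y\text{ simple}\}$ is a subgroup of order at most $d(X)^2$.
\end{lem}

\begin{proof}
The set has at most $d(X)^2$ elements, so it suffices to show that it is closed under products. If $Y,Y'\prec X\ol X$ are simple, then $X\prec YX$ and $X\prec Y'X$. Hence $X\prec Y''X$ for some simple $Y''\prec YY'$. Then $Y''\prec X\ol X$ and $\partial Y''=\partial Y\,\partial Y'$.
\end{proof}

\section{Averaging in the regular affine module}\label{average}

In this section we show that an approximate grading can be corrected to an exact one. We begin with the commutativity constraint which makes this possible in case (U).

Let $\cE$ be a rigid $C^*$-tensor category with simple unit. Fix standard solutions $R_W:1\to\ol WW$ and $\ol R_W:1\to W\ol W$ of the conjugate equations, and consider the formal direct sum
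\[
\mathsf Z=\bigoplus_{W\in\Irr\cE}W\ol W .
\]
The space $\Hom(X,\mathsf Z)\cong\bigoplus_W\Hom(XW,W)$ is the space of affine morphisms between $X$ and $1$, and its natural inner product is the one given by the trace of \cite[Section 3]{DGG}. So $\mathsf Z$ is the object underlying the regular affine module at level zero. Each computation below involves only finitely many summands of $\mathsf Z$.

For simple $Y,W,W'$ and an isometry $v:W'\to YW$, put
\[
v'=\Big(\frac{d(W)}{d(W')}\Big)^{1/2}(1_{\ol{W'}Y}\otimes\ol R_W^{\,*})(1_{\ol{W'}}\otimes v\otimes1_{\ol W})(R_{W'}\otimes1_{\ol W})\;:\;\ol W\to\ol{W'}Y .
\]
Rotation preserves the inner product $\Tr(v^*w)$. Therefore, when $v$ runs through a maximal family of isometries $W'\to YW$ with orthogonal ranges, $v'$ runs through such a family of isometries $\ol W\to\ol{W'}Y$. It follows that
\[
\sigma_Y=\sum_{W,W',v}v^*\otimes v'\;:\;Y\mathsf Z\longrightarrow\mathsf ZY
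\]
is unitary. This is the commutativity constraint of the regular module; see \cite{NY}.

For a finite set $\Phi\subset\Irr\cE$, write $m(\Phi)=\sum_{W\in\Phi}d(W)^2$, and let $\Phi^Y$ be the set of $W\in\Phi$ such that all simple summands of $YW$ lie in $\Phi$. Suppose $T=(T_W)$, with $T_W\in\End(XW)$, is natural in $W$ and $\|T\|=\sup_W\|T_W\|<\infty$. Define
\[
E_\Phi(T)=\frac1{m(\Phi)}\sum_{W\in\Phi}d(W)^2(\id\otimes\tr_W)(T_W)\in\End(X),
\]
where $\tr_W$ is the normalized trace. Let $T^Y$ be the family $T^Y_W=T_{YW}\in\End(XYW)$.

\begin{lem}\label{slide}
For $Y\in\Irr\cE$, we have
$\|E_\Phi(T^Y)-E_\Phi(T)\otimes1_Y\|\leq2\|T\|\big(2-2\,m(\Phi^Y)/m(\Phi)\big)^{1/2}$.
\end{lem}

\begin{proof}
Consider the isometry $\xi=m(\Phi)^{-1/2}\sum_{W\in\Phi}d(W)^{1/2}\ol R_W:1\to\mathsf Z$ and the endomorphism $\widehat T=\bigoplus_WT_W\otimes1_{\ol W}$ of $X\mathsf Z$. Then $E_\Phi(T)=(1\otimes\xi)^*\widehat T(1\otimes\xi)$. Naturality gives $(1_X\otimes v^*)T_{YW}=T_{W'}(1_X\otimes v^*)$, and so
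\[
(1_X\otimes\sigma_Y)\,\widehat{T^Y}=(\widehat T\otimes1_Y)(1_X\otimes\sigma_Y).
\]
Hence $E_\Phi(T^Y)=(1\otimes\zeta)^*(\widehat T\otimes1_Y)(1\otimes\zeta)$, where $\zeta$ is the isometry $\sigma_Y(1_Y\otimes\xi)$.

It remains to compare $\zeta$ with $\xi\otimes1_Y$. By the conjugate equations,
\[
(\ol R_{W'}^{\,*}\otimes1_Y)(v^*\otimes v')(1_Y\otimes\ol R_W)=\Big(\frac{d(W)}{d(W')}\Big)^{1/2}(\id\otimes\Tr_W)(vv^*)=\frac{(d(W)d(W'))^{1/2}}{d(Y)}\,1_Y .
\]
So $(\xi^*\otimes1_Y)\zeta$ is the scalar
\[
t=\frac1{m(\Phi)\,d(Y)}\sum_{W,W'\in\Phi}\dim\Hom(W',YW)\,d(W)d(W')\geq\frac{m(\Phi^Y)}{m(\Phi)} .
\]
Since $\|\zeta-\xi\otimes1_Y\|^2=2-2t$, the lemma follows.
\end{proof}

\begin{defn}
A \emph{F\o lner sequence} is a sequence of finite nonempty sets $\Phi_k\subset\Irr\cE$ with $m(\Phi_k^Y)/m(\Phi_k)\to1$ for every $Y\in\Irr\cE$. An \emph{approximate grading} is a map $c:\Irr\cE\to\R/\Z$ such that, whenever $Z\prec XY$, the element $c(X)+c(Y)-c(Z)$ has a representative $\kappa(X,Y;Z)\in[-\frac18,\frac18]$.
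\end{defn}

\begin{prop}\label{straight}
Let $\cE$ be a complex fusion category, or a rigid $C^*$-tensor category with a F\o lner sequence. For every approximate grading $c$ there is a grading $\tilde c:\Irr\cE\to\R/\Z$ which agrees with $c$ on every group of invertible objects on which $c$ is additive.
\end{prop}

\begin{proof}
Let $\kappa_{X,Y}\in\End(XY)$ be natural in $X$ and $Y$, and act by $\kappa(X,Y;Z)$ on the $Z$-isotypic component when $X,Y$ are simple. We claim that
\begin{equation}\label{cocycle}
\kappa_{X,Y}\otimes1_W+\kappa_{XY,W}=1_X\otimes\kappa_{Y,W}+\kappa_{X,YW}.
\end{equation}
We may assume that $X,Y,W$ are simple. The left side is diagonalized by decomposing first $XY$ and then $(XY)W$. On the $Z$-isotypic component, its eigenvalues lie in $[-\frac14,\frac14]$ and represent $c(X)+c(Y)+c(W)-c(Z)$. So it acts there by the unique such representative. The same holds for the right side, which proves the claim.

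Next we find a bounded function $b:\Irr\cE\to\R$ with
\begin{equation}\label{cobound}
\kappa(X,Y;Z)=b(X)+b(Y)-b(Z)\qquad\text{for }Z\prec XY.
\end{equation}
If $\cE$ is a fusion category, \eqref{cocycle} says that $\kappa$ is a Davydov--Yetter $2$-cocycle. This cohomology vanishes in positive degrees \cite[Theorem 2.27]{ENO}. So \eqref{cobound} has a complex solution, and we take its real part.

In the $C^*$-case, let $b_X\in\End(X)$ be the limit of $E_{\Phi_k}(\kappa_{X,\,\cdot})$ along a fixed free ultrafilter. It is natural in $X$, self-adjoint, and of norm at most $\frac18$. On a simple object it is a real scalar $b(X)$. Apply $E_{\Phi_k}$ to \eqref{cocycle} in the variable $W$, and use Lemma \ref{slide} for the last term. In the limit,
\[
\kappa_{X,Y}+b_{XY}=1_X\otimes b_Y+b_X\otimes1_Y,
\]
which is \eqref{cobound}.

Now $\tilde c=c-b$ is a grading. On a group of invertible objects where $c$ is additive, $\kappa$ vanishes. So $b$ is a bounded homomorphism from this group to $\R$, and hence is zero on it.
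\end{proof}

\section{Structure of categories of bounded degree}\label{structure}

In this section $\cC$ has degree at most $n$, and a quantity is called \emph{bounded} if it is at most a function of $n$ alone. We first locate a large group of invertible bimodules, and then use Section \ref{average} to obtain the grading.

\begin{prop}\label{cover}
There is a bounded number of triples $(a_i,U_i,V_i)$, with $U_i\in\Irr(o,a_i)$, $V_i\in\Irr(a_i,o)$ and $d(U_i)d(V_i)\leq n$, such that every $X\in\Irr\cC$ is isomorphic to $U_igV_i$ for some $i$ and some $g\in\Gamma_{a_i}$.
\end{prop}

\begin{proof}
For $U\in\bB(o,a)$ and $V\in\bB(b,o)$, let $\cS(U,V)$ be the set of $X\in\Irr\cC$ of the form $UX'V$ with $X'\in\Irr(a,b)$. Let $\cS_0(U,V)$ be the subset where $X'$ can be chosen invertible. If $\cS(U,V)$ is nonempty, then $U$ and $V$ are simple and $d(U)d(V)\leq n$.

\smallskip
\noindent{\bf Claim.} \emph{$\cS(U,V)\setminus\cS_0(U,V)$ is covered by a bounded number of sets $\cS(U',V')$ with $d(U')d(V')\geq\sqrt2\,d(U)d(V)$.}
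\smallskip

Let $M_a$ and $M_b$ be the suprema of $d$ on $\Irr(o,a)$ and $\Irr(o,b)$. Both are at most $n^2$ by Remark \ref{degree}. Suppose first that $M_a\geq M_b$. Fix $W\in\Irr(o,a)$ with $d(W)>M_a/\sqrt2$, and let $T$ be the set of simple summands of $\ol WW$. The sets $T^k$ are increasing and closed under duality, and $|T^k|\leq n^{4k}$.

Let $UX'V$ be simple, with $X'$ not invertible. Then $\sqrt2\leq d(X')\leq n$. Hence $d(WX')>M_b$, and $WX'$ is not simple. Since
\[
\End(WX')\cong\Hom(\ol WW,X'\ol{X'}),
\]
the object $X'\ol{X'}$ contains an element of $T$ other than $1$. Let $B_k$ be the sum of the isotypic components of $X'\ol{X'}$ with types in $T^k$. As $X'\ol{X'}$ has at most $n^2$ summands, the chain $B_1\subset B_2\subset B_4\subset\cdots$ satisfies $B_k=B_{2k}$ for some $k\leq2^{n^2}$. The multiplication maps $B_kB_k$ into $B_{2k}$. So Lemma \ref{subalg} applies to $B=B_k$, and $d(B)\geq2$.

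The object $B$ is a sum of at most $n^2$ elements of a set of bounded size which does not depend on $X'$. By Lemma \ref{rigid}, the algebra $B$ lies in one of a bounded number of isomorphism classes. For each class choose $U''$ with $U''\ol{U''}\cong B$. Then $d(U'')\geq\sqrt2$ and $X'\cong U''X''$, so $UX'V\in\cS(UU'',V)$. If $M_b>M_a$, the same argument applied to $\ol{X'}$ enlarges $V$ instead. This proves the claim.

Start from $\Irr\cC=\cS(1,1)$ and apply the claim repeatedly. After more than $2\log_2n$ rounds, the remaining sets $\cS(U,V)$ are empty. Thus $\Irr\cC$ is covered by a bounded number of nonempty sets $\cS_0(U,V)$. For each of them, choose an invertible $g_0\in\bB(a,b)$ and replace $V$ by $g_0V$.
\end{proof}

\begin{prop}\label{neumann}
There are an object $a$ and $U\in\Irr(o,a)$ with $d(U)^2\leq n$ such that $\Gamma_a$, acting by right multiplication, has a bounded number of orbits on $\Irr(a,a)$.
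\end{prop}

\begin{proof}
Take the triples $(a_i,U_i,V_i)$, $1\leq i\leq r$, of Proposition \ref{cover}, and put $\Omega_i=\Irr(o,a_i)/\Gamma_{a_i}$. For $Z\in\Irr(o,a_i)$, let $s(Z)$ be the order of its stabilizer. Elements of the stabilizer are summands of $\ol ZZ$, so $s(Z)\leq d(Z)^2$. Hence $\mu([Z])=d(Z)^2/s(Z)$ defines a measure on $\Omega_i$ with $1\leq\mu([Z])\leq n^4$.

For $X\in\Irr\cC$, define a stochastic matrix on $\Omega_i$ by
\[
p_X([Z],[Z'])=\frac{d(Z')}{d(X)\,d(Z)\,s(Z')}\sum_{g\in\Gamma_{a_i}}\dim\Hom(Z'g,XZ).
\]
Frobenius reciprocity gives $\mu(x)p_X(x,y)=\mu(y)p_{\ol X}(y,x)$. So $\mu$ is stationary, and $(P_Xf)(x)=\sum_yp_X(x,y)f(y)$ is a contraction on $\bigoplus_i\ell^2(\Omega_i,\mu)$ which preserves the integral over each $\Omega_i$. A product $P_XP_Y$ is a convex combination of the operators $P_{X'}$ with $X'\prec YX$.

Let $\xi=(\delta_{[U_i]})_i$ and $\eta=(\delta_{[\ol{V_i}]})_i$. If $X\cong U_igV_i$, then $U_ig\prec X\ol{V_i}$, and so $p_X([\ol{V_i}],[U_i])\geq n^{-2}$. Therefore
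\[
\langle P_X\xi,\eta\rangle\geq n^{-2}\qquad\text{for all }X\in\Irr\cC .
\]
Let $\zeta$ be the vector of least norm in the closed convex hull of the $P_X\xi$. This hull is invariant under the contractions $P_X$, so $\zeta$ is fixed by all of them. It is nonnegative and attains its maximum on each $\Omega_i$. Any two points of $\Omega_i$ are joined by some $p_X$, so by the maximum principle $\zeta$ is a constant $t_i$ on $\Omega_i$. By Fatou's lemma, $t_i\,\mu(\Omega_i)\leq\mu([U_i])\leq n^4$. Thus
\[
n^{-2}\leq\langle\zeta,\eta\rangle\leq\sum_{i=1}^r\frac{n^8}{\mu(\Omega_i)},
\]
and $|\Omega_i|\leq\mu(\Omega_i)\leq rn^{10}$ for some $i$.

Put $a=a_i$, and let $U$ be whichever of $U_i$ and $\ol{V_i}$ has the smaller dimension. Then $d(U)^2\leq n$. Every $Y\in\Irr(a,a)$ is a summand of $\ol UZ$ for some $Z\in\Irr(o,a)$, and $\ol UZ$ has at most $n^3$ summands. So there are at most $n^3|\Omega_i|$ orbits in $\Irr(a,a)$.
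\end{proof}

\begin{prop}\label{schur}
Let $\cD$ be a category of kind {\rm(U)} or {\rm(F)} and of degree at most $n$. Suppose that its group $\Gamma$ of invertible objects has at most $r$ orbits on $\Irr\cD$ under right multiplication. Then $\cD_{ad}$ is a fusion category of rank bounded in terms of $n$ and $r$.
\end{prop}

\begin{proof}
In this proof, bounds may also depend on $r$. Put $\cE=\cD_{ad}$ and $\Lambda=\Gamma\cap\Irr\cE$. Let $S$ be the set of simple summands of the objects $X\ol X$, $X\in\Irr\cD$. Since $X\ol X$ depends only on the orbit $X\Gamma$, we have $|S|\leq rn^2$. The set $S$ contains $1$, generates $\cE$, and is stable under duality and under conjugation by $\Gamma$.

\smallskip
\noindent{\bf Step 1:} \emph{a central subgroup of bounded index.} If $X$ and $Xg$ are both in $\cE$, then so is $g\prec\ol XXg$. So $\Lambda$ has at most $r$ orbits on $\Irr\cE$. The number of orbits meeting $S^k$ increases strictly until all of them are met. We may therefore choose representatives $Y_1=1,Y_2,\dots$ in $S^r$. Put
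\[
K=\{g\in\Lambda:Y_lg\prec YY_j\text{ for some }j,l\text{ and some }Y\in S\}\subset S^{2r+1}.
\]
By induction on $k$, every element of $S^k$ is of the form $Y_jg$ with $g\in\langle K\rangle$. For an element of $\Lambda$ this forces $j=1$, so $K$ generates $\Lambda$.

Let $\Lambda_0$ be the kernel of the conjugation action of $\Lambda$ on the set $S^{2r+1}$. It has bounded index, and it fixes $K$ and all the $Y_j$. Hence $gZ\cong Zg$ for all $g\in\Lambda_0$ and $Z\in\Irr\cE$; in particular, $\Lambda_0$ is abelian. Choose representatives $Z_1=1,\dots,Z_q$ for its orbits on $\Irr\cE$, where $q$ is bounded. It remains to bound $|\Lambda_0|$.

Let $K_0\subset\Lambda_0$ consist of all $g$ such that $Z_lg\prec Z_iZ_j$ for some $i,j,l$, together with one element $g_Y$ for each $Y\in S$, chosen so that $Y\cong Z_ig_Y$ for some $i$. The set $K_0$ has bounded size and contains the stabilizer in $\Lambda_0$ of each $Z_i$. As above, it generates $\Lambda_0$.

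In case (U), $\cE$ has a F\o lner sequence. Indeed, let $(F_k)$ be one for the finitely generated abelian group $\Lambda_0$, and put $\Phi_k=\bigcup_iZ_iF_k$. For fixed $Y$, the summands of $YZ_ig$ are of the form $Z_lhg$ with $h$ in a finite set independent of $g$. So $|\Phi_k\setminus\Phi_k^Y|=o(|F_k|)$, while $|\Phi_k|\geq|F_k|$ and $1\leq d\leq n$.

\smallskip
\noindent{\bf Step 2:} \emph{an approximate grading.} Put $N=\lfloor n^2\rfloor!$, and suppose that $|\Lambda_0|>(8N)^{|K_0|}$. Evaluation on $K_0$ embeds the dual group of $\Lambda_0$ in $(\R/\Z)^{K_0}$. Divide this torus into $8^{|K_0|}$ boxes of side $\frac18$. One box contains more than $N^{|K_0|}$ characters, whereas at most $N^{|K_0|}$ characters are killed by $N$. Taking a difference, we obtain $\varphi:\Lambda_0\to\R/\Z$ with
\[
N\varphi\neq0\qquad\text{and}\qquad\varphi(K_0)\subset[-\tfrac18,\tfrac18]+\Z .
\]
This arc contains no nontrivial subgroup, so $\varphi$ vanishes on the stabilizers of the $Z_i$. Hence $c(Z_ig)=\varphi(g)$ is well defined on $\Irr\cE$. A simple summand of $(Z_ig)(Z_jh)$ is of the form $Z_lkgh$ with $k\in K_0$. Therefore $c$ is an approximate grading.

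\smallskip
\noindent{\bf Step 3:} \emph{the contradiction.} By Proposition \ref{straight}, there is a grading $\tilde c:\Irr\cE\to\R/\Z$ which equals $\varphi$ on $\Lambda_0$. By Lemma \ref{support}, for each $X\in\Irr\cD$ the values of $\tilde c$ on the summands of $X\ol X$ form a group of order at most $n^2$. So $N\tilde c$ vanishes on $S$, and hence on all of $\Irr\cE$. This contradicts $N\varphi\neq0$. Thus $|\Lambda_0|\leq(8N)^{|K_0|}$, and $|\Irr\cE|\leq q|\Lambda_0|$ is bounded.
\end{proof}

\begin{rem}\label{ring}
Consider the commutative based ring with basis $\{t^k,t^k\tau:k\in\Z\}$ and relation $\tau^2=1+(t+t^{-1})\tau$. It has degree $1+\sqrt2$, and its invertible elements have two orbits. But its adjoint subring is the whole ring. So Proposition \ref{schur} cannot be proved from fusion rules alone.
\end{rem}

We can now solve Problem \ref{cprob}.

\begin{thm}\label{main}
There is a function $f$ with the following property. Let $\cC$ be a rigid $C^*$-tensor category with simple unit, or a complex fusion category, of degree at most $n$. Then there is a connected separable algebra $A\in\cC$ (a Q-system in the first case) with $d(A)\leq n$, such that the category of $A$-bimodules is a group-graded extension of a fusion category of rank at most $f(n)$ and degree at most $n^2$.

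Conversely, a category of kind {\rm(U)} which is Morita equivalent to a group-graded extension of a fusion category has finite degree.
\end{thm}

\begin{proof}
Take $a$ and $U$ from Proposition \ref{neumann}, and put $A=U\ol U$ and $\cD=\bB(a,a)$. By Remark \ref{degree}, $\cD$ has degree at most $n^2$. Now apply Proposition \ref{schur} and Lemma \ref{universal}.

For the converse, let $\cD_e$ be a fusion category and $X\in\Irr\cD$. Then $X\ol X\in\cD_e$, and each $Y\in\Irr\cD_e$ occurs in it $\dim\Hom(X,YX)\leq d(Y)$ times. So $d(X)^2\leq\sum_{Y\in\Irr\cD_e}d(Y)^2$. Finite degree is a Morita invariant by Remark \ref{degree}.
\end{proof}

For the applications we need a form of the theorem which takes place inside $\cC$.

\begin{cor}\label{inside}
With $\cC$ and $A$ as in Theorem \ref{main}, there is a fusion subcategory $\cF\subset\cC$ of bounded rank, containing $A$, such that every $X\in\Irr\cC$ is a summand of a right $A$-module $P$ with $P\otimes_A\ol P\in\cF$.
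\end{cor}

\begin{proof}
Keep the notation of the previous proof. By Lemma \ref{support}, the summands of $\ol UU$ are supported on a subgroup $H$ of the grading group, with $|H|\leq n$. Each graded component of $\cD$ is of the form $\cD_eZ$ and so has bounded rank. Hence the subcategory $\cD_H$ of objects supported on $H$ has bounded rank.

Let $\cF$ consist of the summands of the objects $UY\ol U$ with $Y\in\cD_H$. It is closed under products because $\ol UU\in\cD_H$, and it is clearly closed under duality. So it is a fusion subcategory of bounded rank containing $A$.

Given $X$, we have $X\prec U(\ol UXU)\ol U$, so $X\prec UZ\ol U$ for some $Z\in\Irr\cD$. Take $P=UZ\in\bB(o,a)$. Its underlying object in $\cC$ is $UZ\ol U$, and $P\otimes_A\ol P=U(Z\ol Z)\ol U\in\cF$.
\end{proof}

\begin{cor}\label{fusioncor}
{\rm(i)} For each $n$, only finitely many non-pointed complex fusion categories of degree at most $n$ have no nontrivial proper fusion subcategory.

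{\rm(ii)} Let $\cC$ be a complex fusion category of Frobenius--Perron dimension $D$ and rank at least $\varepsilon D$. Then $\cC$ has a fusion subcategory of dimension at least $\varepsilon D/2$ and degree at most $(2/\varepsilon)^{3/\varepsilon}$. Theorem \ref{main} therefore applies to this subcategory, with bounds depending only on $\varepsilon$.
\end{cor}

\begin{proof}
(i) If $\cF$ is trivial, then $A=1$ and every simple object is invertible. Otherwise $\cC=\cF$ has bounded rank and degree. This leaves finitely many fusion rings, and each has finitely many categorifications \cite{ENO}.

(ii) Let $S=\{X\in\Irr\cC:d(X)^2\leq2/\varepsilon\}$, and use the weight $m$ of Section \ref{average}. At most $\varepsilon D/2$ simple objects lie outside $S$, so $m(S)\geq\varepsilon D/2$. For $X\in\Irr\cC$, let $XS$ be the set of simple summands of the $XY$, $Y\in S$. Since $\sum_Yd(Y)\dim\Hom(Z,XY)=d(X)d(Z)$, we have
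\[
d(X)\,m(S)=\sum_{Z\in XS}d(Z)\sum_{Y\in S}d(Y)\dim\Hom(Z,XY)\leq d(X)\,m(XS).
\]
If $X_j$ has word length $3j$ with respect to $S$, the sets $X_jS$ are disjoint. There are thus at most $2/\varepsilon$ such values of $j$, and all word lengths are less than $6/\varepsilon$. The subcategory generated by $S$ has the required properties.
\end{proof}

\section{Thoma's theorem}\label{quantum}

We first combine Corollary \ref{inside} with a fibre functor, which produces commutativity. After that we treat the converse, and the passage from type I to bounded degree.

\begin{prop}\label{comm}
Let $\cC$ and $\cF$ be as in Corollary \ref{inside}, and let $\Psi$ be a tensor functor from $\cC$ to finite dimensional vector spaces. The natural endomorphisms $\eta$ of $\Psi$ satisfying
\begin{equation}\label{biinv}
\eta_{YX}=1\otimes\eta_X\quad\text{and}\quad\eta_{XY}=\eta_X\otimes1\qquad\text{for all }Y\in\cF,\ X\in\cC
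\end{equation}
commute with each other.
\end{prop}

\begin{proof}
It suffices to check this on $\Psi(P)$, for $P$ as in Corollary \ref{inside}. The algebra $\Psi(A)$ is separable, and $\Psi(P)$ is a right module over it. The functor $\Psi$ preserves relative tensor products and duals of modules. So $\Psi(P\otimes_A\ol P)$ is the algebra $\End_{\Psi(A)}(\Psi(P))$, and the morphism $(P\otimes_A\ol P)\otimes P\to P$ gives its usual action on $\Psi(P)$.

Apply naturality and \eqref{biinv} to $P\otimes A\to P$. This gives $\eta_P\in\End_{\Psi(A)}(\Psi(P))$. Apply them to $(P\otimes_A\ol P)\otimes P\to P$. This shows that $\eta_P$ lies in the centre of that algebra.
\end{proof}

For a surjection of Hopf algebras $\pi:H\to H'$, put
\[
{}^\pi H^\pi=\{x\in H:(\pi\otimes\id)\Delta(x)=1\otimes x,\ \ (\id\otimes\pi)\Delta(x)=x\otimes1\}.
\]
A \emph{finite quantum subgroup} $\F$ of a compact quantum group $\G$ is given by a surjection of Hopf $*$-algebras $\pi:\Pol(\G)\to C(\F)$ with $|\F|=\dim C(\F)<\infty$. We then write $\Pol(\F\backslash\G/\F)$ for the above algebra. Likewise, a finite quantum subgroup $\F$ of the discrete dual $\widehat\G$ is given by a fusion subcategory $\cF$ of $\Rep\G$, and $\ell^\infty(\F\backslash\widehat\G/\F)$ consists of the elements of $\ell^\infty(\widehat\G)$ satisfying \eqref{biinv}.

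In both cases, let $h_\F$ be the Haar state of $\F$ composed with the restriction map. Then $E=(h_\F\otimes\id\otimes h_\F)\Delta^{(2)}$ is a conditional expectation from $C^u(\G)$, respectively $\ell^\infty(\widehat\G)$, onto the closed algebra of functions on the double coset space. Since $h_\F$ dominates $|\F|^{-1}$ times the counit,
\begin{equation}\label{pp}
E(x)\geq|\F|^{-2}x\qquad\text{for }x\geq0 .
\end{equation}
The next lemma is of a known type (compare \cite{FK}).

\begin{lem}\label{index}
Let $E$ be a conditional expectation of a unital $C^*$-algebra $B$ onto a commutative unital subalgebra $Z$, with $E(x)\geq\lambda x$ for all $x\geq0$. Then every irreducible representation $\rho$ of $B$ has dimension at most $\lambda^{-2}$.
\end{lem}

\begin{proof}
Pass to biduals, and regard $B(H_\rho)$ as a direct summand of $B^{**}$. Let $e\in B(H_\rho)$ be the projection onto a unit vector $\xi$, and let $q_1,\dots,q_k\in Z^{**}$ be orthogonal projections with sum $1$. Since $Z^{**}$ is commutative, $E(e)=E(\sum_iq_ieq_i)$. Therefore
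\[
\lambda\leq\|E(e)\|\leq\max_i\|\rho(q_i)\xi\|^2 .
\]
If all $\rho(q_i)$ are nonzero, we can choose $\xi$ so that the right side is $1/k$. Hence $\dim\rho(Z^{**})\leq\lambda^{-1}$.

Each minimal projection of $\rho(Z^{**})$ is $\rho(q)$ for a minimal projection $q$ of $Z^{**}$. If $e\leq\rho(q)$ has rank one, then $E(e)=tq$ with $t\geq\lambda$. Summing over an orthogonal family of such $e$ shows that $\rho(q)$ has rank at most $\lambda^{-1}$.
\end{proof}

\begin{thm}\label{moore}
There is a function $f_1$ such that the following hold.

{\rm(i)} Let $H$ be a semisimple Hopf algebra over $\C$ whose simple modules have dimension at most $n$. Then there is a Hopf surjection $\pi:H\to H'$ with $\dim H'\leq f_1(n)$ such that ${}^\pi H^\pi$ is commutative.

{\rm(ii)} If the irreducible representations of a compact quantum group $\G$ have dimension at most $n$, then $\widehat\G$ has a finite quantum subgroup $\F$ with $|\F|\leq f_1(n)$ such that $\ell^\infty(\F\backslash\widehat\G/\F)$ is commutative. Conversely, if this algebra is commutative for some finite $\F$, then the irreducible representations of $\G$ have dimension at most $|\F|^4$.
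\end{thm}

\begin{proof}
(i) Apply Corollary \ref{inside} to the fusion category $\Rep H$. The quotient $H'=\bigoplus_{Y\in\Irr\cF}\End_\C(Y)$ of $H$ is a Hopf algebra of bounded dimension, because $\cF$ is closed under products and duals. Elements of ${}^\pi H^\pi$ define natural endomorphisms of the forgetful functor satisfying \eqref{biinv}. So they commute, by Proposition \ref{comm}.

(ii) By \cite{KS}, $\G$ is of Kac type, so intrinsic dimensions in $\Rep\G$ are ordinary dimensions. Apply Corollary \ref{inside} and Proposition \ref{comm} to $\Rep\G$. The converse follows from \eqref{pp} and Lemma \ref{index}.
\end{proof}

From now on, $\G$ is a compact quantum group of Kac type; equivalently, $\widehat\G$ is unimodular. Its Haar state $h$ is a trace. The finite dimensional $*$-representations of $\Pol(\G)$ form a rigid $C^*$-tensor category with simple unit, in which $d$ is the ordinary dimension.

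\begin{lem}\label{typeI}
If $M=L^\infty(\G)$ is of type I, then the irreducible representations of $C^u(\G)$ have bounded dimension.
\end{lem}

\begin{proof}
The algebra $M$ is finite, so it is a direct sum of algebras of type I$_k$ with $k<\infty$. Choose $k$ such that the central projection $z$ onto the summands of type I$_j$, $j\leq k$, has $h(z)>\frac12$.

Let $\rho$ be a finite dimensional irreducible $*$-representation of $\Pol(\G)$. By invariance of $h$, the map $(\rho\otimes\id)\Delta$ extends to a trace preserving embedding $\theta:M\to B(H_\rho)\otimes M$. The projections $\theta(z)$ and $1\otimes z$ both have trace greater than $\frac12$, so their product is nonzero. Hence there is an irreducible representation $\sigma$ of the $C^*$-algebra $M$ with $\sigma(z)=1$ and $(\id\otimes\sigma)\theta(z)\neq0$. It has dimension at most $k$. The finite dimensional representation $(\id\otimes\sigma)\theta$ of $M$ then contains an irreducible $\sigma'$ with $\sigma'(z)=1$, again of dimension at most $k$. On restricting to $\Pol(\G)$, we get $\sigma'\prec\rho\otimes\sigma$. By Frobenius reciprocity $\rho\prec\sigma'\otimes\ol\sigma$, so $\dim\rho\leq k^2$.

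The finite dimensional representations of $M$ separate its points. So $\Pol(\G)$ embeds in a product of matrix algebras of size at most $k^2$, and satisfies the standard polynomial identity of degree $2k^2$. This identity passes to the weak closure in every representation of $C^u(\G)$. It fails in matrices of size greater than $k^2$, which proves the lemma.
\end{proof}

Suppose now that all irreducible representations of $C^u(\G)$ have dimension at most $n$. Apply Corollary \ref{inside} to the category of finite dimensional $*$-representations of $\Pol(\G)$. As in the proof of Theorem \ref{moore}(i), the subcategory $\cF$ defines a finite quantum subgroup $\F$ with $|\F|\leq f_1(n)$. By Proposition \ref{comm}, elements of $\Pol(\F\backslash\G/\F)$ commute in every finite dimensional $*$-representation. These representations separate points, so $\Pol(\F\backslash\G/\F)$ is commutative.

Conversely, if $\Pol(\F\backslash\G/\F)$ is commutative, then \eqref{pp} and Lemma \ref{index} bound the dimensions of the irreducible representations of $C^u(\G)$ by $|\F|^4$. Such a $C^*$-algebra is of type I, and so is every von Neumann algebra it generates. Together with Lemma \ref{typeI}, this establishes the following theorem.

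\begin{thm}\label{thoma}
For a compact quantum group $\G$ of Kac type, the following are equivalent.
\begin{itemize}
\item[(a)] $L^\infty(\G)$ is of type I.
\item[(b)] $C^u(\G)$ is of type I.
\item[(c)] The irreducible representations of $C^u(\G)$ have bounded dimension.
\item[(d)] $\G$ has a finite quantum subgroup $\F$ such that $\Pol(\F\backslash\G/\F)$ is commutative.
\end{itemize}
If the dimensions in {\rm(c)} are at most $n$, one can take $|\F|\leq f_1(n)$. If {\rm(d)} holds, they are at most $|\F|^4$.
\end{thm}

\begin{rem}
Theorems \ref{moore} and \ref{thoma} answer Problem \ref{qprob}. When $\Pol(\G)$ is the group algebra of a discrete group $\Gamma$, a finite quantum subgroup is dual to a finite quotient $\Gamma/N$, and $\Pol(\F\backslash\G/\F)=\C[N]$. So (d) says that $\Gamma$ is virtually abelian, and we recover the theorems of Thoma and Isaacs--Passman. The Kac hypothesis cannot be dropped: for $0<q<1$, the algebra $C(SU_q(2))$ is of type I and has infinite dimensional irreducible representations.
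\end{rem}

\end{document}
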